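\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\pa}{\partial}
\newcommand{\de}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Extremely tilted fluids in expanding spacetimes: future stability and scattering from infinity for all sound speeds beyond radiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

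\begin{document}
\maketitle

\begin{abstract}
We consider the Einstein--Euler system with positive cosmological constant and pressure $K\rho$, in the regime where the fluid velocity becomes null at infinity. We prove that every solution of this type with closed spatial slices is nonlinearly future stable, for all $1/3<K<1$ and without symmetry. This confirms an expectation of Fournodavlos, Marshall and Oliynyk, who proved stability of homogeneous solutions for $K<3/7$ with one fluid and for $K<5/7$ with two. We also solve the scattering problem: smooth data at infinity determine a unique solution, and every extremely tilted solution arises in this way. Both results rest on one weighted energy estimate for the remainder after an asymptotic solution is subtracted. The estimate holds in both time directions and is uniform in the Lorentz factor of the fluid. The results extend to any finite number of fluids.
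\end{abstract}

\section{Introduction}
The subject of this paper is the late-time behaviour of solutions to the Einstein--Euler system
\begin{equation}\label{eq:EE}
\Ric[\bg]-\tfrac12R[\bg]\,\bg+\Lambda\bg=T,\qquad \dv_{\bg}T=0,\qquad T=(1+K)\rho\,u^\flat\otimes u^\flat+K\rho\,\bg,
\end{equation}
in $3+1$ dimensions. Here $\rho>0$ is the density and $u$ is the future unit velocity. We normalise $\Lambda=3$ and assume throughout that $1/3<K<1$, so that sound travels faster than in radiation. In this range the expansion accelerates a moving fluid towards the speed of light \cite{LEUW,Ren}.

We work on $\cM=(0,\tau_0]\times\Sigma$, where $\Sigma$ is a closed $3$-manifold. The level sets $\Sigma_\tau$ are spacelike, and $\tau$ decreases to the future. Set
$$\mu=\frac{3K-1}{1-K}\in(0,\infty),\qquad \eps=\tau^\mu,\qquad \theta=\tau\pa_\tau .$$
We describe $U=(\bg,\rho,u)$ by the rescaled variables
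\begin{equation}\label{eq:variables}
g=\tau^2\bg,\qquad P=-\rho^{\frac{K}{1+K}}u^\flat,\qquad p=P|_{T\Sigma_\tau},\qquad e^{\ell}=\tau^{-2}\rho^{\frac{1-K}{1+K}} .
\end{equation}
We write $f=\cO(\tau^a)$ if $f$ and all its derivatives with respect to $\theta$ and $x\in\Sigma$ are $O(\tau^a)$.

\begin{definition}\label{def:tilt}
A smooth triple $U$ on $\cM$ is \emph{extremely tilted} if, for some $\nu>0$,
$$g=-\de\tau^2+h_0+\cO(\tau^\nu),\qquad p=p_0+\cO(\tau^\nu),\qquad \ell=\ell_0+\cO(\tau^\nu),$$
where $h_0$ is a Riemannian metric, $p_0$ a nowhere vanishing $1$-form, and $\ell_0$ a function on $\Sigma$.
\end{definition}

For such a triple $\rho\sim\tau^{2(1+K)/(1-K)}$, and the Lorentz factor of $u$ relative to $\Sigma_\tau$ grows like $\eps^{-1}$. By \emph{scattering data} we mean smooth $h_0,p_0,\ell_0$ as above, together with a smooth symmetric $2$-tensor $h_3$ such that
\begin{equation}\label{eq:data}
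\tr_{h_0}h_3=0,\qquad \dv_{h_0}h_3=-\tfrac23(1+K)e^{\ell_0}|p_0|_{h_0}\,p_0 .
\end{equation}
With $h_2=\Ric[h_0]-\frac14R[h_0]h_0$, we say that a solution \emph{attains} these data if
\begin{equation}\label{eq:expansion}
\begin{gathered}
g=-\de\tau^2+h+\cO(\tau^\infty),\qquad h=h_0+\tau^2h_2+\tau^3h_3+\cO(\tau^4),\\
p=p_0+\cO(\tau),\qquad \ell=\ell_0+\cO(\tau^{\min(1,2\mu)}),
\end{gathered}
\end{equation}
where $h$ is a family of metrics on $\Sigma$.

There are two main theorems. The first concerns the forward problem.

\begin{theorem}[Future stability and forward asymptotics]\label{thm:forward}
Let $1/3<K<1$, and let $\bar U$ be an extremely tilted solution of \eqref{eq:EE} on $\cM$. There exist $N_0,d_0,C>0$ with the following property. Take smooth Cauchy data which satisfy the constraint equations and lie at distance $d\le d_0$ in $H^{N_0}(\Sigma)$ from the data of $\bar U$ on $\Sigma_{\tau_0}$. Then their maximal future development $U$ is future causally geodesically complete. It can be identified with an extremely tilted solution on $\cM$ such that
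\begin{equation}\label{eq:close}
\sup_{0<\tau\le\tau_0}\|(g-\bar g,\;p-\bar p,\;\ell-\bar\ell)\|_{H^5(\Sigma_\tau)}\le Cd .
\end{equation}
Moreover, every extremely tilted solution attains some scattering data after a change of coordinates near $\tau=0$.
\end{theorem}

\begin{remark}
The closest earlier results are due to Fournodavlos, Marshall and Oliynyk. They proved stability of a class of homogeneous extremely tilted solutions on $\mathbb S^3$ for $1/3<K<3/7$, and left open whether an instability occurs for larger $K$ \cite{FMO1}. They later treated two-fluid Bianchi~I solutions for $1/3<K<5/7$, and stated the expectation that stability holds for all $1/3<K<1$ \cite{FMO2}. The full range was known on a fixed de Sitter background \cite{MO}, following \cite{Ol21}, and for two fluids in Gowdy symmetry, by work of Marshall reported in \cite{FMO2}. Theorem~\ref{thm:forward} removes the restriction on $K$. It also allows any closed $\Sigma$, and backgrounds which are far from homogeneous.
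\end{remark}

\begin{remark}
For $0\le K\le1/3$ the FLRW solutions are future stable \cite{RS,Sp,HS,LV}. For $K>1/3$, Rendall \cite{Ren} predicted that the density contrast blows up near zeros of $p_0$; see \cite{Ol24,Mar}. We do not study that situation here.
\end{remark}

The second theorem shows that scattering data can be prescribed at will.

\begin{theorem}[Scattering from infinity]\label{thm:scattering}
Let $1/3<K<1$. For any scattering data there exist $\tau_0>0$ and a smooth solution of \eqref{eq:EE} on $(0,\tau_0]\times\Sigma$ which attains them. Any two solutions attaining the same data are related by a diffeomorphism between neighbourhoods of $\tau=0$.
\end{theorem}

\begin{remark}
Formal series with these data were constructed in \cite[Theorem 4]{Ren}. Our theorems show that each such series is the expansion of a true solution, and that these solutions form an open set in the space of Cauchy data. We know of no earlier existence result for general smooth data with $K>1/3$. For the vacuum analogues, see \cite{Fr,Hin,Lei}.
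\end{remark}

\begin{remark}
Scattering data exist on every closed $3$-manifold. The Euler characteristic is zero, so there is a nowhere vanishing $p_0$. If $h_0$ has no conformal Killing fields, as is generically the case, then \eqref{eq:data} can be solved for $h_3$ by inverting the conformal vector Laplacian.
\end{remark}

\subsection{Existence of solutions with prescribed scattering data}
We prove Theorem~\ref{thm:scattering} in \textbf{Section~\ref{sec:scattering}}. The strategy is the one used by Bernhardt \cite{Ber} for linear waves on Schwarzschild--de Sitter, which in turn draws on \cite{LS}. One builds an asymptotic solution $\bar U$, solves a sequence of finite problems, and controls the remainder by a weighted energy estimate. The new difficulty is to find such an estimate for a self-gravitating fluid with unbounded Lorentz factor.

In Section~\ref{sec:setup} we fix a gauge $Z=0$ and collect $g^{-1},p,\ell$ and some of their weighted derivatives into one unknown $W$. For any quantity $f$ computed from $U$ we put $\delta f=f-\bar f$, where $\bar f$ is computed from $\bar U$. The energy $E_N$, defined in \eqref{eq:energy}, satisfies
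\begin{equation}\label{eq:coercive}
\|\delta W\|_{H^N}^2\lesssim_N E_N\lesssim_N\|\delta W\|_{H^{N+1}}^2 .
\end{equation}

\begin{proposition}[Weighted energy estimate]\label{prop:energy}
Let $\bar U$ be extremely tilted and solve \eqref{eq:EE} up to errors $\cO(\tau^\infty)$. There are $\eta,\tau_1>0$ and $A\ge1$, depending only on $\bar U$, such that the following holds. Let $U$ be a smooth solution in the gauge $Z=0$ on a subinterval of $(0,\tau_1]$, with $\|\delta W\|_{C^3(\Sigma_\tau)}\le\eta$. Then for all $N\ge5$ and $m\ge0$,
\begin{equation}\label{eq:main}
|\theta E_N|\le(A+C_N\tau)E_N+C_N\|\delta W\|_{L^2}^2+C_{N,m}\tau^{2m}.
\end{equation}
The constants do not depend on $U$. The last term is absent if $\bar U$ is an exact solution.
\end{proposition}

We explain the idea informally. The usual symmetric hyperbolic energy controls $\eps\,\delta\ell$ at the same level as the derivatives of the metric. The Einstein equations contain the source $\tau^4\delta\ell$. Closing the estimate in this way requires $\tau^{4-\mu}$ to be small, that is, $K<5/7$.

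We instead estimate $\ell$ by its acoustic wave equation, whose energy controls the derivative of $\ell$ along the flow with no factor of $\eps$. The source of this equation contains one derivative of $p$ too many. Up to terms of size $\eps^2$, however, this derivative appears only through a tensor $\gamma$ which degenerates in the direction of motion. We recover exactly these derivatives from the continuity and vorticity equations, by an elliptic estimate which survives the degeneration.

\begin{remark}
The splitting of the Euler equations into wave, transport and div--curl parts is well known for bounded Lorentz factor; see \cite{DS} and the references there. What is new here is a version of it which is uniform as $\eps\to0$.
\end{remark}

\subsection{Future stability}
Theorem~\ref{thm:forward} is proved in \textbf{Section~\ref{sec:forward}}. Towards the future, \eqref{eq:main} allows $E_N$ to grow like $\tau^{-A}$, with $A$ independent of $N$. At lowest order we treat the equations as ODEs and obtain decay. Interpolation between these two bounds closes the argument when $N$ is large. This device comes from work on big bang formation; see \cite{FRS}.

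\subsection{Several fluids}
In \textbf{Section~\ref{sec:several}} we consider fluids which interact only through gravity.

\begin{theorem}\label{thm:several}
Theorems~\ref{thm:forward} and~\ref{thm:scattering} hold for any finite number of fluids with parameters $K_1,\dots,K_r\in(1/3,1)$. Each fluid is required to satisfy Definition~\ref{def:tilt}, and the right hand side of the divergence condition in \eqref{eq:data} is summed over the fluids.
\end{theorem}

The homogeneous backgrounds of \cite{FMO1,FMO2} are extremely tilted, by the asymptotics derived in those papers. We therefore obtain:

\begin{corollary}
The tilted $\mathbb S^3$ solutions of \cite{FMO1} and the tilted two-fluid Bianchi~I solutions of \cite{FMO2} are nonlinearly future stable for all values of the equation of state parameters in $(1/3,1)$.
\end{corollary}

\section{Geometry and equations in conformal variables}\label{sec:setup}

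\subsection{Notation}
Fix an extremely tilted \emph{reference} $\bar U$, with limits $h_0,p_0,\ell_0$. We may assume $\nu\le\min(1/2,2\mu)$. Let $g_0=-\de\tau^2+h_0$. We write $\nabla$ for the connection of $g$, and $D_\alpha$ for that of $g_0$. Greek indices are spacetime indices, with $x^0=\tau$, and Latin indices are spatial. Without an index, $D$ is the spatial connection of $h_0$. Norms and integrals are taken on $\Sigma_\tau$ with respect to $h_0$ unless indicated otherwise.

Let $G=g^{-1}$ and $V=GP$, so that $V^0>0$. Define
$$L=\frac{V}{V^0}=\pa_\tau+v^i\pa_i,\qquad q=\tau L\ell,\qquad \kappa=1+\mu,\qquad \sigma=\eps^2e^{\kappa\ell}.$$
On $\tau$-dependent tensors on $\Sigma$ we use the operators $D_L=\pa_\tau+v^iD_i$ and $\cL=\pa_\tau+\mathrm{Lie}_v$. Our unknown is
$$W=(G,\ \theta G,\ \tau DG,\ p,\ \ell,\ q).$$
Then $\bar W=W_0+\cO(\tau^\nu)$, where $W_0=(g_0^{-1},0,0,p_0,\ell_0,0)$. Choose $\eta$ so small that on the set $\mathcal U=\{|W-W_0|\le2\eta\}$ we have $g^{00}<0$, $(g^{ij})>0$ and $p\ne0$. Choose $\tau_1\le1$ so that $|\bar W-W_0|\le\eta$ for $\tau\le\tau_1$.

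A function of $(\tau,x,W)$, and possibly of further arguments, is \emph{regular} if it is bounded, together with all its derivatives with respect to $\theta$, $x$ and the other arguments, when $\tau\le\tau_1$, $W\in\mathcal U$ and the further arguments are bounded. The letter $F$ denotes regular functions, which may change from line to line. Note that $\eps$ is regular, while $\eps^{-1}$ is not.

\subsection{The Einstein equations}
Let $w=\nabla\tau+\pa_\tau$, so that $w^\alpha=g^{0\alpha}+\delta_0^\alpha$. By the conformal transformation law of the Ricci tensor, the Einstein equations are equivalent to $\cR=0$, where
\begin{equation}\label{eq:R}
\begin{gathered}
\cR=\Ric[g]+2\tau^{-1}\nabla^2\tau+(\tau^{-1}\square_g\tau-3\tau^{-2}w^0)g-S,\\
S=\tau^2e^\ell\big[(1+K)P\otimes P+\tfrac12(1-K)\sigma g\big].
\end{gathered}
\end{equation}
We use Oliynyk's conformal wave gauge \cite{Ol16}, with a source adapted to $\bar U$. Let
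\begin{equation}\label{eq:Z}
H^\lambda=g^{\alpha\beta}(\Gamma[g]-\Gamma[g_0])^\lambda_{\alpha\beta},\qquad Z=H+2\tau^{-1}w-\mathfrak f,\qquad \mathfrak f=\bar H+2\tau^{-1}\bar w .
\end{equation}
Thus $\bar Z=0$ and $\tau\mathfrak f=\cO(\tau^\nu)$. The \emph{reduced equations} are $\cR^{\alpha\beta}=\nabla^{(\alpha}Z^{\beta)}-\tau^{-1}Z^0g^{\alpha\beta}$.

Recall that $\Ric^{\alpha\beta}=\frac12g^{\lambda\lambda'}D_\lambda D_{\lambda'}g^{\alpha\beta}+\nabla^{(\alpha}H^{\beta)}$, up to terms quadratic in first derivatives of $G$ and terms of order zero. We also have $\square_g\tau=-H^0$ and $\nabla^{(\alpha}w^{\beta)}=\nabla^\alpha\nabla^\beta\tau-\frac12\pa_\tau g^{\alpha\beta}$. The Hessian of $\tau$ therefore cancels, and after multiplication by $2\tau^2$ the reduced equations read
\begin{equation}\label{eq:reduced}
\tau^2g^{\lambda\lambda'}D_\lambda D_{\lambda'}g^{\alpha\beta}+2\theta g^{\alpha\beta}+4g^{0(\alpha}w^{\beta)}-2w^0g^{\alpha\beta}=Q^{\alpha\beta}+\tau^\nu F(W).
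\end{equation}
Here $Q$ is a quadratic form in $(\theta G,\tau DG)$ whose coefficients depend smoothly on $G$. With $a^{\alpha\beta}=g^{\alpha\beta}/|g^{00}|$, this implies
\begin{equation}\label{eq:wave}
\theta^2G-2\tau a^{0i}D_i\theta G-\tau^2a^{ij}D_iD_jG=F(W).
\end{equation}

We use the standard local theory for the reduced equations coupled to the Euler equations, in either time direction; see \cite{CB,Sp}. Smooth data give a unique smooth solution, and Cauchy stability holds with Lipschitz bounds around smooth solutions. A solution extends past any $\tau>0$ up to which $W$ stays in $\mathcal U$ and is bounded in $H^5$. By the Bianchi identity, $Z$ solves a linear homogeneous wave equation. It vanishes identically if $Z=0$ and the constraints hold initially, and then \eqref{eq:EE} holds.

\subsection{The Euler equations}
In the variables \eqref{eq:variables}, the normalisation of $u$ and the Euler equations are
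\begin{equation}\label{eq:euler}
G(P,P)=-\sigma,\qquad \iota_V\de P=0,\qquad \dv_g(e^\ell V)=0 .
\end{equation}
Let $h$, $\phi$, $\chi$ be the induced metric, lapse and shift of $g$, and put $p^i=h^{ij}p_j$. The first equation gives
$$V^0=\phi^{-1}\big(|p|_h^2+\sigma\big)^{1/2},\qquad v^i=p^i/V^0-\chi^i .$$
In the frame $(L,\pa_i)$ the inverse metric is
\begin{equation}\label{eq:frame}
G=g^{00}L\otimes L+n^i(L\otimes\pa_i+\pa_i\otimes L)+\gamma^{ij}\pa_i\otimes\pa_j,\qquad \gamma^{ij}=h^{ij}-\frac{p^ip^j}{|p|_h^2+\sigma},
\end{equation}
where $n^i=g^{0i}-g^{00}v^i$. Since $p\neq0$, the quantities $V^0,v,n,\gamma$ are regular functions of $(G,p,\ell)$. So are
$$\Theta=(V^0)^2-\tfrac12\kappa\sigma g^{00},\qquad c=\frac{\kappa e^{\kappa\ell}}{2\Theta},$$
and $V^0,\Theta,c$ have positive lower bounds. Direct differentiation gives
\begin{equation}\label{eq:dv}
\frac{\pa v^i}{\pa p_j}=\frac{\gamma^{ij}}{V^0},\qquad \frac{\pa v^i}{\pa\ell}=\eps^2F(W).
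\end{equation}
Finally, let $B_{\alpha\beta}=\nabla_\alpha P_\beta$, and let $\Omega_{ij}=D_ip_j-D_jp_i$ be the spatial vorticity. Note that $\tau B_{ij}-\tau D_ip_j$ is linear in $(\theta G,\tau DG)$ with regular coefficients.

\begin{lemma}\label{lem:fluid}
The Euler equations are equivalent to
\begin{gather}
2V^0D_Lp_i=V^\alpha V^\beta D_ig_{\alpha\beta}-\kappa\sigma D_i\ell,\label{eq:p}\\
\Theta q=-\tau V^0\gamma^{ij}B_{ij}+\mu g^{00}\sigma+\kappa\sigma\tau n^iD_i\ell .\label{eq:div}
\end{gather}
They imply
\begin{equation}\label{eq:lie}
\cL p=-D(\sigma/V^0),\qquad \cL\Omega=0,\qquad \tau\cL(D\ell)=Dq .
\end{equation}
If also $\cR=0$, then
\begin{multline}\label{eq:acoustic}
\tau Lq-2c\eps^2\tau n^iD_iq-c\eps^2\tau^2\gamma^{ij}D_iD_j\ell\\
=\Theta^{-1}\tau^2\gamma^{ik}\gamma^{jl}B_{ij}B_{lk}+F(W)+\eps^2F(W,\tau Dp,\tau D\ell).
\end{multline}
\end{lemma}

\begin{proof}
The first two equations of \eqref{eq:euler} give, respectively,
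\begin{equation}\label{eq:BL}
B(\cdot,L)=-\frac{\de\sigma}{2V^0},\qquad B(L,\cdot)=-\frac{\de\sigma}{2V^0}.
\end{equation}
The spatial part of the second identity is \eqref{eq:p}. It is equivalent to $\iota_V\de P=0$, because this form always annihilates $V$. The third equation of \eqref{eq:euler} says that $g^{\alpha\beta}B_{\alpha\beta}=-V^0L\ell$. Inserting \eqref{eq:frame}, \eqref{eq:BL} and $\tau L\sigma=(2\mu+\kappa q)\sigma$ turns it into \eqref{eq:div}.

Cartan's formula gives $\mathrm{Lie}_LP=\de(P(L))=-\de(\sigma/V^0)$. Restriction to $\Sigma_\tau$ gives the first identity in \eqref{eq:lie}. The other two follow because $\cL$ commutes with the exterior derivative of $\Sigma$.

Taking the divergence of $\nabla_VV=-\frac12\nabla\sigma$ and using $\dv_gV=-V\ell$, we obtain the Raychaudhuri equation
$$V(V\ell)-\tfrac12\square_g\sigma=B_{\alpha\beta}B^{\beta\alpha}+\Ric[g](V,V).$$
We multiply it by $\tau^2$, and write $\equiv$ for equality up to terms like the last two in \eqref{eq:acoustic}. By \eqref{eq:R}, $\tau^2\Ric[g](V,V)\equiv0$. Since $V(V^0)=\nabla^2\tau(V,V)-\frac12g^{0\alpha}\pa_\alpha\sigma$, we have $\tau^2V(V\ell)\equiv(V^0)^2\tau Lq$. By \eqref{eq:p}, both $\tau D_Lv$ and $\tau Dv$ are regular functions of $(W,\tau Dp,\tau D\ell)$. Hence \eqref{eq:frame} gives
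$$\tau^2\square_g\sigma\equiv\kappa\sigma\tau^2g^{\alpha\beta}D_\alpha D_\beta\ell\equiv\kappa\sigma\big(g^{00}\tau Lq+2\tau n^iD_iq+\tau^2\gamma^{ij}D_iD_j\ell\big).$$
Lastly, expand $B_{\alpha\beta}B^{\beta\alpha}$ using \eqref{eq:frame}. By \eqref{eq:BL}, every term which contains $L$ has a factor $\de\sigma$. Therefore $\tau^2B_{\alpha\beta}B^{\beta\alpha}\equiv\tau^2\gamma^{ik}\gamma^{jl}B_{ij}B_{lk}$. Dividing by $\Theta$ proves \eqref{eq:acoustic}.
\end{proof}

If $\bar U$ solves \eqref{eq:EE} up to $\cO(\tau^\infty)$, the same computations show that it satisfies \eqref{eq:reduced} and the equations of Lemma~\ref{lem:fluid} up to $\cO(\tau^\infty)$. We also record that \eqref{eq:wave}, \eqref{eq:p}, \eqref{eq:acoustic} and the definition of $q$ form a system
\begin{equation}\label{eq:J}
\theta W=F(J),\qquad J=(W,\ \tau DW,\ \eps^2\tau^2D^2\ell).
\end{equation}

\section{Scattering from infinity}\label{sec:scattering}
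We construct asymptotic solutions in Section~\ref{sec:asymp} and prove \textbf{Proposition~\ref{prop:energy}} in Section~\ref{sec:energy}. Together they yield \textbf{Theorem~\ref{thm:scattering}} in Section~\ref{sec:existence}.

\subsection{The construction of asymptotic solutions}\label{sec:asymp}
Suppose that $g=-\de\tau^2+h$, and let $k=\frac12h^{-1}\pa_\tau h$, a $(1,1)$-tensor. The Gauss and Codazzi equations give
\begin{equation}\label{eq:gauss}
\begin{aligned}
\cR_{00}&=-\pa_\tau\tr k+\tau^{-1}\tr k-|k|_h^2-S_{00},\\
\cR_{0i}&=(\dv_hk)_i-D_i\tr k-S_{0i},\\
\cR^i{}_j&=\pa_\tau k^i{}_j-2\tau^{-1}k^i{}_j-\tau^{-1}(\tr k)\delta^i_j+(\tr k)k^i{}_j+\Ric[h]^i{}_j-S^i{}_j .
\end{aligned}
\end{equation}
Denote spatial trace-free parts by a circle. The Euler equations, together with $\cR_{00}=0$ and $\cR^\circ=0$, take the form
\begin{equation}\label{eq:ode}
\begin{aligned}
\theta p&=\tau F,&(\theta-1)\tr k&=-\tau\big(|k|_h^2+S_{00}\big),\\
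\theta\ell&=-\mu\sigma/\Theta+\tau F,\qquad&(\theta-2)k^\circ&=-\tau\big((\tr k)k+\Ric[h]-S\big)^\circ .
\end{aligned}
\end{equation}
In this display $F$ stands for smooth functions of $(x,\eps^2,h,Dh,k,p,Dp,\ell,D\ell)$.

For one fluid, the next lemma is essentially \cite[Theorem 4]{Ren}. We give a proof in our variables, which also covers several fluids.

\begin{lemma}\label{lem:formal}
For any scattering data there is a triple $\bar U$ of the form \eqref{eq:expansion}, with $\bar g=-\de\tau^2+\bar h$ exactly, which solves \eqref{eq:EE} up to $\cO(\tau^\infty)$. The fields $\bar h,\bar p,\bar\ell$ have full expansions in the powers $\tau^s$, $s\in I=\mathbb N_0+2\mu\mathbb N_0$.
\end{lemma}

\begin{proof}
We first solve \eqref{eq:ode} in formal series. The set $I$ is discrete and closed under addition. Each term on the right of \eqref{eq:ode} has a factor $\tau$ or $\tau^{2\mu}$. Its coefficient at $\tau^s$ therefore involves only coefficients of $h,k,p,\ell$ of order less than $s$.

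We choose $p_s$, $\ell_s$ and $h_{s+1}$ in order of increasing $s>0$, so as to remove the errors of order $\tau^s$. Adding $\tau^{s+1}h_{s+1}$ to $h$ adds $\frac12(s+1)\tau^sh_0^{-1}h_{s+1}$ to $k$, up to higher order. The error in the last equation is the $h$-symmetric tensor $\tau\cR^\circ$, whose lowest coefficient is $h_0$-symmetric. So there is a unique symmetric choice of $h_{s+1}$, except for its trace when $s=1$ and its trace-free part when $s=2$.

The recursion gives $k=O(\tau)$ and $h=h_0+O(\tau^2)$, and we have $S=O(\tau^2)$. Hence in both exceptional cases the relevant coefficient on the right vanishes. We choose $\tr k_1=\frac14R[h_0]$ and $k_2^\circ=\frac32h_0^{-1}h_3$. The resulting series has the form \eqref{eq:expansion}.

It remains to show that $f=\frac13\cR^i{}_i$ and $j_i=\cR_{0i}$ vanish. Since $\dv_{\bg}T=0$, the Bianchi identity for $\bg$ gives
$$\tfrac32\pa_\tau f+(\tr k)f=\dv_hj,\qquad (\pa_\tau-2\tau^{-1}+\tr k)j=-\tfrac12Df .$$
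If $s$ is the lowest exponent occurring in $(f,j)$, then $sf_s=0$ and $(s-2)j_s=0$. But $f_0=0$ by the choice of $\tr k_1$, and $j_2=0$ by \eqref{eq:data}. Thus $f=j=0$. Borel's lemma now gives smooth fields with these expansions, which may be differentiated term by term.
\end{proof}

We call $\bar U$ an \emph{asymptotic solution}. The next lemma shows that there are no other asymptotics. Its second step follows the vacuum argument of \cite[Theorem 5]{Ren}.

For a spacetime vectorfield $\zeta=\cO(\tau^\nu)$, let $\Phi_\zeta=\exp(\tau\zeta)$, where $\exp$ is the exponential map of $g_0$. In the coordinates $(\log\tau,x)$ this map tends to the identity in $C^1$ as $\tau\to0$. It is therefore a diffeomorphism between neighbourhoods of $\tau=0$.

\begin{lemma}\label{lem:normal}
Let $U$ be an extremely tilted solution. There is $\zeta=\cO(\tau^\nu)$ such that $\Phi_\zeta^*U$ differs by $\cO(\tau^\infty)$ from an asymptotic solution. If $U$ attains given scattering data, then $U$ itself differs by $\cO(\tau^\infty)$ from the asymptotic solution with those data.
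\end{lemma}

\begin{proof}
\emph{Step 1: Gaussian form.} The pullback by $\Phi_\zeta$ is extremely tilted with the same limits, and its conformal metric is $(1+\zeta^0)^{-2}\Phi_\zeta^*g$. Suppose that we add $\xi=\cO(\tau^a)$ to $\zeta$, with $a\ge\nu$. Up to $\cO(\tau^{a+\nu})$, the $00$-component of this metric changes by $-2\theta\xi^0$ and the $0i$-components change by $(\theta+1)\xi_i$. Both $\theta$ and $\theta+1$ can be inverted on $\cO(\tau^a)$ by integration from $\tau=0$. We can thus remove errors of order $\nu,2\nu,\dots$ in turn. An asymptotic sum of the corrections gives $g=-\de\tau^2+h+\cO(\tau^\infty)$. This step is not needed if \eqref{eq:expansion} holds.

\emph{Step 2: the expansion.} Now \eqref{eq:ode} holds, and the expressions \eqref{eq:gauss} vanish, up to $\cO(\tau^\infty)$. Suppose that $(\theta-\lambda)f=\cO(\tau^a)$. If $a<\lambda$, then $f=\cO(\tau^a)$. If $a>\lambda$, then $f=\tau^\lambda f_\lambda(x)+\cO(\tau^a)$.

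We start from $k=\cO(\tau^{\nu-1})$. If $k=\cO(\tau^a)$ with $a>-1$, then the right hand sides of the equations for $k$ are $\cO(\tau^{\min(2a+1,1)})$. After finitely many iterations we get $k=\cO(\tau^{3/4})$, and so $h=h_0+\cO(\tau^{7/4})$. One more iteration gives
$$k=\tau k_1+\tau^2k_2+\cO(\tau^{5/2}),\qquad \tr k_2=0 .$$
The equation $\cR^i{}_j=0$ at order $\tau^0$ shows that $h_0k_1=h_2$. The equation $\cR_{0i}=0$ at order $\tau^2$ shows that $h_3=\frac23h_0k_2$ satisfies \eqref{eq:data}.

Let $\bar U$ be the asymptotic solution with these data. Then $\delta(h,p,\ell)=\cO(\tau^\nu)$ and $\delta k=\cO(\tau^{5/2})$. Suppose that $\delta(h,k,p,\ell)=\cO(\tau^a)$. The differences of the right hand sides of \eqref{eq:ode} and of $\theta h=2\tau hk$ are then $\cO(\tau^{a+\nu})$. The initial bounds exclude the homogeneous solutions, so $\delta(h,k,p,\ell)=\cO(\tau^{a+\nu})$. The lemma follows by induction.
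\end{proof}

\subsection{The weighted energy estimate}\label{sec:energy}
Throughout this subsection we assume the hypotheses of Proposition~\ref{prop:energy}, and write $\|\cdot\|$ for the $L^2$ norm. Constants denoted by $A$ depend only on $\bar U$. Constants denoted by $C$, or implicit in $\lesssim$, may also depend on $N$ and $m$. By hypothesis $W$ is bounded in $C^3$. Hence $J$ is bounded in $C^1$, and $\theta W$ is bounded.

We introduce the degenerate norms
$$|\xi|_\gamma^2=\gamma^{ij}\langle\xi_i,\xi_j\rangle,\qquad |X|_{\gamma\gamma}^2=\gamma^{ik}\gamma^{jl}\langle X_{ij},X_{kl}\rangle .$$
Any further indices are contracted with $h_0$. In $|Dy|_\gamma$, the tensor $\gamma$ acts on the outermost derivative. The corresponding $L^2$ norms are $\|\cdot\|_\gamma$ and $\|\cdot\|_{\gamma\gamma}$.

Let $\xi^\perp$ be the part of a covector $\xi$ which is $h$-orthogonal to $p$. By \eqref{eq:frame}, $|\xi|_\gamma^2$ is uniformly comparable to $|\xi^\perp|^2+\eps^2|\xi|^2$. In particular,
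\begin{equation}\label{eq:compare}
A^{-1}\eps|\xi|\le|\xi|_\gamma\le A|\xi|,\qquad \eps^2|X|\le A|X|_{\gamma\gamma}.
\end{equation}
The first observation is that the flow preserves these norms, with no loss in $\eps$.

\begin{lemma}\label{lem:gamma}
We have $|\tau(\cL\gamma)(\xi,\xi)|\le A|\xi|_\gamma^2$. Consequently, for any tensor field $y$ and any weight $\omega>0$ with $|\tau L\omega|\le A\omega$,
\begin{equation}\label{eq:transport}
\Big|\theta\int\omega|Dy|_\gamma^2-2\int\omega\gamma^{ij}\langle D_iy,D_j(\tau D_Ly)\rangle\Big|\le A\int\omega|Dy|_\gamma^2+C\tau\int\omega|Dy|_\gamma|y|,
\end{equation}
where only $C$ depends on the rank of $y$.
\end{lemma}

\begin{proof}
The symmetric tensor $\pi=\tau\cL\gamma$ is bounded, because $\gamma$ is a regular function of $W$. By \eqref{eq:frame}, $\gamma^{ij}p_j=\eps^2F(W)$. By \eqref{eq:lie}, $|\cL p|\le A\eps^2$. The Leibniz rule then gives $|\pi^{ij}p_j|\le A\eps^2$. Splitting $\xi$ into $\xi^\perp$ and a multiple of $p$, we find that
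$$|\pi(\xi,\xi)|\le A\big(|\xi^\perp|^2+\eps^2|\xi|^2\big),$$
which is the first claim. Next,
$$\tau L|Dy|_\gamma^2=\pi^{ij}\langle D_iy,D_jy\rangle+2\gamma^{ij}\big\langle D_iy,\ D_j(\tau D_Ly)+\tau v^k[D_k,D_j]y\big\rangle .$$
Multiplying by $\omega$ and integrating over $\Sigma$ gives \eqref{eq:transport}.
\end{proof}

We denote top-order differences by a dot:
$$\dot G=D^N\delta G,\qquad \dot p=D^N\delta p,\qquad \dot\ell=D^N\delta\ell,\qquad \dot q=D^N\delta q,\qquad \dot v=D^N\delta v,\qquad \dot\Omega=D^{N-1}\delta\Omega .$$
The energy is
\begin{multline}\label{eq:energy}
E_N=\int_{\Sigma_\tau}\Big(|\delta W|^2+|\dot G|^2+|\theta\dot G|^2+\tau^2a^{ij}\langle D_i\dot G,D_j\dot G\rangle\\
+|\dot p|^2+|\dot\ell|^2+|\dot q|^2+c\eps^2\tau^2|D\dot\ell|_\gamma^2+\tau^2|D\dot\Omega|_\gamma^2\Big).
\end{multline}
The coefficients $a,c,\gamma$ are those of the solution $U$. We abbreviate $E=E_N$. By \eqref{eq:compare},
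\begin{equation}\label{eq:control}
\|D^N\delta W\|+\eps^2\tau\|D\dot\ell\|\le AE^{1/2},
\end{equation}
and \eqref{eq:coercive} follows by interpolation.

The second observation is that commuting the transport equations produces top-order terms only in the degenerate norm.

\begin{lemma}\label{lem:commute}
Let $z$ be $\Omega$ or $D\ell$, and let $y=D^{N-1}\delta z$. Then $D^{N-1}\delta(\cL z)=D_Ly+f$, where
$$\|Df\|_\gamma\lesssim\|Dy\|_\gamma+\|D\dot v\|_\gamma+\|\delta W\|_{H^N}.$$
\end{lemma}

\begin{proof}
We have $\delta(\cL z)=\cL\delta z+\mathrm{Lie}_{\delta v}\bar z$. Schematically, therefore,
$$f=\sum_{a=1}^ND^av*D^{N-a}\delta z+D^{N-1}(\mathrm{Lie}_{\delta v}\bar z),$$
up to curvature terms with at most $N-2$ derivatives on $v$ and $\delta z$ in total. Apply $D_i$. The only terms with $N$ derivatives on $\delta z$ or $N+1$ derivatives on $\delta v$ are
$$Dv*D_iy,\qquad \delta z*D_i\dot v,\qquad \bar z*D_i\dot v .$$
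In each of them the free index $i$ sits on the top-order factor. Their $\gamma$-norms are thus bounded by $C(\|Dy\|_\gamma+\|D\dot v\|_\gamma)$.

In all other terms write $v=\bar v+\delta v$. The terms linear in the differences are bounded in $L^2$ by $C(\|\delta v\|_{H^N}+\|\delta z\|_{H^{N-1}})$. The same bound holds for the products $D^a\delta v*D^{N+1-a}\delta z$ with $2\le a\le N$, by \eqref{eq:product} applied to the bounded fields $D^2\delta v$ and $D\delta z$. It also holds for the curvature terms, by \eqref{eq:product}. Finally, $\|\delta v\|_{H^N}+\|\delta z\|_{H^{N-1}}\lesssim\|\delta W\|_{H^N}$ by Lemma~\ref{lem:moser}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
Let
$$R=\|\delta W\|_{H^{N-1}}+\tau E^{1/2}+\tau^m,$$
where the last term is omitted if $\bar U$ is exact. Call a field \emph{admissible} if its $L^2$ norm is at most $AE^{1/2}+CR$. By \eqref{eq:control}, $\|\delta J\|_{H^{N-1}}\lesssim R$. Lemma~\ref{lem:moser} therefore gives
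\begin{equation}\label{eq:linearise}
\|D^N\delta F(J)-F'(J)D^N\delta J\|\lesssim R
\end{equation}
for any regular $F$. The pointwise operator norm of $F'(J)$ does not depend on $N$. So we may subtract the equations of $\bar U$, apply $D^N$, and keep only the linearised terms. Reordering derivatives in these terms also costs $CR$. We will show that
\begin{equation}\label{eq:goal}
|\theta E|\le AE+CE^{1/2}R .
\end{equation}

\emph{Step 1: the metric and the transport terms.} By \eqref{eq:wave}, \eqref{eq:p}, $\tau L\ell=q$ and \eqref{eq:control}, the fields
$$\theta^2\dot G-2\tau a^{0i}D_i\theta\dot G-\tau^2a^{ij}D_iD_j\dot G,\qquad \tau D_L\dot p,\qquad \tau D_L\dot\ell$$
are admissible. Pair them with $\theta\dot G$, $\dot p$ and $\dot\ell$ respectively, and integrate by parts. By \eqref{eq:J} we also have $\|\theta\delta W\|\lesssim R$. This proves the bound \eqref{eq:goal} for the first six terms of \eqref{eq:energy}.

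\emph{Step 2: the additional derivative of $p$.} Let $X_{ij}=D_i\dot p_j$, where $j$ is the index of the $1$-form $p$. We claim that
\begin{equation}\label{eq:gain}
\tau\|X\|_{\gamma\gamma}\le AE^{1/2}+CR .
\end{equation}
Equation \eqref{eq:div} has the form $\tau\gamma^{ij}D_ip_j=F(W)+\eps^2F(W)\cdot\tau D\ell$. Hence $\tau\gamma^{ij}X_{ij}$ is admissible.

Let $\psi=D^{N-1}\delta p$, and use $D_k\delta p_j=D_j\delta p_k+\delta\Omega_{kj}$ for one of the derivatives in $\dot p$. Up to the ordering of the indices other than $i$ and $j$,
$$X_{ij}=D_iD_j\psi+D_i\dot\Omega_{\,\cdot\,j}+r_{ij},\qquad \|r\|\lesssim\|\delta p\|_{H^{N-1}} .$$
Since $\gamma$ is bounded, both the $\gamma\gamma$-norm and the $\gamma$-trace of the middle term are at most $A|D\dot\Omega|_\gamma$. Since $\gamma$ is bounded in $C^2$, Lemma~\ref{lem:elliptic} applies to $\psi$ with a constant independent of $\tau$. It gives
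$$\|X\|_{\gamma\gamma}\le\|\gamma^{ij}X_{ij}\|+A\|D\dot\Omega\|_\gamma+C\|\delta p\|_{H^N}.$$
Multiplying by $\tau$ proves \eqref{eq:gain}.

Next we apply Lemma~\ref{lem:moser} at order $N+1$ to $v$, as a function of $(G,p,\ell)$. By \eqref{eq:dv},
$$\big\|D_i\dot v^k-(V^0)^{-1}\gamma^{kj}X_{ij}\big\|\lesssim\|D\dot G\|+\eps^2\|D\dot\ell\|+\|\delta W\|_{H^N}.$$
The $\gamma$-norm in $i$ of $\gamma^{kj}X_{ij}$ is at most $A|X|_{\gamma\gamma}$. Therefore
\begin{equation}\label{eq:v}
\tau\|D\dot v\|_\gamma\lesssim E^{1/2}+R .
\end{equation}

\emph{Step 3: the vorticity.} By $\cL\Omega=0$, Lemma~\ref{lem:commute} and \eqref{eq:v}, we have $\tau\|D(\tau D_L\dot\Omega)\|_\gamma\lesssim R$. Apply \eqref{eq:transport} with $y=\dot\Omega$ and $\omega=\tau^2$. This proves the bound \eqref{eq:goal} for the last term of \eqref{eq:energy}.

\emph{Step 4: the acoustic energy.} Apply \eqref{eq:linearise} to \eqref{eq:acoustic}. On the right, $N+1$ derivatives of $\delta p$ arise in two places. The first term contributes $2\Theta^{-1}\tau^2\gamma^{ik}\gamma^{jl}X_{ij}B_{lk}$, which is bounded by $A\tau|X|_{\gamma\gamma}$ by the Cauchy--Schwarz inequality. The last term contributes at most $A\eps^2\tau|X|$, which has the same bound by \eqref{eq:compare}. The terms on the right with $N+1$ derivatives of $\delta\ell$ are bounded by $A\eps^2\tau|D\dot\ell|$. So by \eqref{eq:control} and \eqref{eq:gain},
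$$\tau D_L\dot q-2c\eps^2\tau n^iD_i\dot q-c\eps^2\tau^2\gamma^{ij}D_iD_j\dot\ell$$
is admissible. Pair this with $\dot q$ and integrate by parts. The term in which the derivative falls on $c\gamma^{ij}$ is at most $A\eps^2\tau^2\|D\dot\ell\|\|\dot q\|\le AE$. With $\omega=c\eps^2\tau^2$ we obtain
\begin{equation}\label{eq:ac1}
\Big|\theta\int|\dot q|^2+2\int\omega\gamma^{ij}\langle D_i\dot\ell,D_j\dot q\rangle\Big|\le AE+CE^{1/2}R .
\end{equation}
On the other hand, the last identity in \eqref{eq:lie} and Lemma~\ref{lem:commute} give $\tau D_L\dot\ell=\dot q-\tau f$. By \eqref{eq:v}, $\eps\tau^2\|Df\|_\gamma\lesssim R$. Then \eqref{eq:transport} with $y=\dot\ell$ yields
\begin{equation}\label{eq:ac2}
\Big|\theta\int\omega|D\dot\ell|_\gamma^2-2\int\omega\gamma^{ij}\langle D_i\dot\ell,D_j\dot q\rangle\Big|\le AE+CE^{1/2}R .
\end{equation}
The cross terms cancel in the sum of \eqref{eq:ac1} and \eqref{eq:ac2}. This completes the proof of \eqref{eq:goal}.

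Finally, for any $\lambda>0$ we have $\|\delta W\|_{H^{N-1}}\le\lambda E^{1/2}+C_\lambda\|\delta W\|$ by interpolation. Choose $\lambda$ so that $C\lambda\le1$ in \eqref{eq:goal}. Young's inequality then gives \eqref{eq:main}, with $A$ independent of $N$.
\end{proof}

\subsection{Existence and uniqueness: proof of Theorem~\ref{thm:scattering}}\label{sec:existence}
We take the asymptotic solution of Lemma~\ref{lem:formal} as the reference $\bar U$.

\emph{Data for the finite problems.} On $\Sigma_s$, with $s$ small, we prescribe $g=\bar g$ and $\pa_\tau g=\pa_\tau\bar g$. Then $Z=0$ on $\Sigma_s$. The constraint equations prescribe values of $T_{00}$ and $T_{0i}$ which differ from those of $\bar U$ by $O(s^\infty)$ in every $C^k$. We achieve these values by adjusting the fluid. With $z=\sigma/|p|_h^2$,
$$T_{00}=\tau^2e^\ell|p|_h^2(1+K+z),\qquad T_{0i}=-(1+K)\tau^2e^\ell|p|_h\sqrt{1+z}\;p_i .$$
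The ratio $T_{00}/|T_{0\,\cdot}|_h$ depends only on $z$. Its derivative at $z=0$ is $(1-K)/(2+2K)\ne0$. Hence $z$, $e^\ell|p|_h^2$ and $p/|p|_h$ are smooth functions of $\tau^{-2}T_{0\alpha}$, uniformly in $s$, and they change by $O(s^\infty)$. Since $\bar z\sim s^{2\mu}$, the new $z$ is positive. We recover $\ell$ from $z\,e^\ell|p|_h^2=\eps^2e^{(1+\kappa)\ell}$, and then $p$. These data satisfy the constraints exactly. Using \eqref{eq:div} for $q$, we have $\delta W=O(s^\infty)$ in every $C^k(\Sigma_s)$.

\emph{The limit.} Let $U_s$ be the solution of \eqref{eq:EE} with these data, in the gauge $Z=0$, for $\tau\ge s$. As long as $\|\delta W\|_{C^3}\le\eta$, Proposition~\ref{prop:energy} gives $\theta E_N\le B_NE_N+C_{N,m}\tau^{2m}$ for some constant $B_N$. For $2m>B_N$ we conclude that
\begin{equation}\label{eq:backward}
E_N(\tau)\le(\tau/s)^{B_N}E_N(s)+C_{N,m}\tau^{2m}\le C'_{N,m}\tau^{2m},
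\end{equation}
uniformly in $s$. First take $N=5$. Since $H^5\subset C^3$, a continuity argument shows that $U_s$ exists and satisfies $\|\delta W\|_{C^3}\le\eta/2$ on $[s,\tau_0]$, where $\tau_0>0$ does not depend on $s$. Then \eqref{eq:backward} holds there for every $N$, and \eqref{eq:J} gives the same decay for the $\theta$-derivatives of $\delta W$. By the Arzel\`a--Ascoli theorem, a subsequence converges as $s\to0$ to a smooth solution $U$ with $Z=0$ and $\delta W=\cO(\tau^\infty)$. This solution attains the data.

\emph{Uniqueness.} Let $U'$ attain the same data. By Lemma~\ref{lem:normal}, it differs from $\bar U$ by $\cO(\tau^\infty)$. We first put it in our gauge.

Let $\square_{\bg}\Phi$ denote the tension field of a map $\Phi:(\cM,\bg)\to(\cM,g_0)$. Then $\square_{\bg}\mathrm{id}=-\tau^2(H+2\tau^{-1}\nabla\tau)$. By \eqref{eq:Z}, the pushforward $\Phi_*U'$ satisfies $Z=0$ if and only if
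$$\square_{\bg'}\Phi=(2\tau\pa_\tau-\tau^2\mathfrak f)\circ\Phi .$$
Put $\Phi=\Phi_\zeta$ and divide by $\tau$. The equation becomes a semilinear wave system
$$\tau^2g'^{\alpha\beta}D_\alpha D_\beta\zeta=F(\zeta,\theta\zeta,\tau D\zeta),$$
with $F$ regular for small arguments. We have $F(0)=\cO(\tau^\infty)$, because $Z'=\cO(\tau^\infty)$. Solve this system with zero data on $\Sigma_s$. The wave estimate in Step~1 of the preceding proof gives \eqref{eq:backward} for $\|(\zeta,\theta\zeta,\tau D\zeta)\|_{H^N}^2$. Letting $s\to0$ as before, we obtain a solution $\zeta=\cO(\tau^\infty)$.

Now $U$ and $\Phi_*U'$ both satisfy $Z=0$, and they differ by $\cO(\tau^\infty)$. Apply Proposition~\ref{prop:energy} with $U$ as an exact reference; this leaves $\mathfrak f$ unchanged. For small $\tau$ we get $E_5(\tau)\le(\tau/s)^{B_5}E_5(s)$, which tends to zero as $s\to0$. Hence $\Phi_*U'=U$ near $\tau=0$. \qed

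\section{Stability and asymptotics of forward solutions}\label{sec:forward}
In this section we prove \textbf{Theorem~\ref{thm:forward}}. The reference is now the given exact solution $\bar U$. We choose the constants in the order $\eta$, $A$, $N$, $\tau_1$, $d_0$. Decreasing $\tau_1$ does not affect the constants in Proposition~\ref{prop:energy}, and the implicit constants in the next two subsections are also independent of $\tau_1$.

\subsection{Pointwise decay estimates}
Let $U$ be a smooth solution with $Z=0$ and $\|\delta W\|_{C^3}\le\eta$ on $[\tau_*,\tau_1]$, where $\tau_*>0$. Set
$$d_1=E_N(\tau_1)^{1/2},\qquad b=d_1+\sup_{[\tau_*,\tau_1]}\|\delta W\|_{H^5},\qquad Y=(\theta G,\ \tau DG,\ \theta p,\ \theta\ell,\ q).$$

\begin{lemma}\label{lem:decay}
If $\eta$ is small enough, depending only on $\bar U$, then on $[\tau_*,\tau_1]$
\begin{equation}\label{eq:decay}
|\delta w|+|\delta Y|\lesssim(\tau/\tau_1)^\nu\,(d_1+\tau_1^\nu b).
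\end{equation}
\end{lemma}

\begin{proof}
Let $\Xi=(w,\theta w,\theta g^{ij})$. Insert $g^{0\alpha}=w^\alpha-\delta^\alpha_0$ and $\tau^2\pa_\tau^2=\theta^2-\theta$ into \eqref{eq:reduced}. This gives
$$\theta\Xi=\mathsf M\Xi+\mathcal N(g^{ij},\Xi)+\mathcal E,\qquad \mathsf M(w,w',k)=\big(w',\ 3w'-2w,\ 3k-2w^0h_0^{-1}\big).$$
Here $\mathcal N$ is smooth, $\mathcal N(\cdot,0)=0$ and $\pa_\Xi\mathcal N(h_0^{-1},0)=0$. The term $\mathcal E$ collects $\tau^\nu F(W)$ and all terms containing a spatial derivative. Each spatial derivative comes with a factor $\tau$, so $|\delta\mathcal E|\lesssim\tau^\nu\|\delta W\|_{C^1}$.

The endomorphism $\mathsf M$ is diagonalisable with eigenvalues $1,2,3$. We measure $\Xi$ in a bundle metric for which the eigenspaces are orthogonal, so that $\langle\mathsf M\Xi,\Xi\rangle\ge|\Xi|^2$. For small $\eta$ we have $|\pa_\Xi\mathcal N|\le1/4$ on $\mathcal U$. Since $\bar\Xi=O(\tau^\nu)$, it follows that $|\delta\mathcal N|\le\frac14|\delta\Xi|+C\tau^\nu b$. Hence
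$$\theta|\delta\Xi|\ge\tfrac34|\delta\Xi|-C\tau^\nu b .$$
Multiply by $\tau^{-3/4}$ and integrate from $\tau$ to $\tau_1$. As $\nu\le1/2$, we get $|\delta\Xi|\lesssim(\tau/\tau_1)^{3/4}d_1+\tau^\nu b$. This proves \eqref{eq:decay} for $w$ and $\theta G$.

Next, $|\tau D\delta G|\lesssim\tau b$, and $|\theta\delta p|\lesssim\tau b$ by \eqref{eq:p}. From \eqref{eq:div}, $\theta\bar G=O(\tau^\nu)$ and $\eps^2\le\tau^\nu$ we get $|\delta q|\lesssim|\delta\Xi|+\tau^\nu b$. The bound for $\theta\delta\ell$ follows from $\theta\ell=q-\tau v^iD_i\ell$.
\end{proof}

\subsection{Closing the estimates}
Since $\bar U$ is exact, \eqref{eq:main} and Gr\"onwall's inequality give
\begin{equation}\label{eq:growth}
\|\delta Y\|_{H^{N-1}}\lesssim\|\delta W\|_{H^N}\lesssim(\tau_1/\tau)^{A/2}\,b .
\end{equation}
For the first inequality we used \eqref{eq:p}, the definition of $q$, and Lemma~\ref{lem:moser}. Because $A$ is independent of $N$, we can fix $N$ so large that $\vartheta=5/(N-1)$ satisfies
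$$\nu(1-\vartheta)-\tfrac12A\vartheta\ge\tfrac12\nu .$$
In particular $\vartheta\le1/2$. We interpolate between \eqref{eq:decay} and \eqref{eq:growth}, and use $d_1+\tau_1^\nu b\le2b$, to find
$$\|\delta Y\|_{H^5}\lesssim(\tau/\tau_1)^{\nu/2}(d_1+\tau_1^\nu b)^{1/2}\,b^{1/2}.$$
Each component of $W$ either occurs in $Y$ or has its $\theta$-derivative in $Y$. Integrating against $\de\tau/\tau$ therefore gives
$$b\lesssim d_1+(d_1+\tau_1^\nu b)^{1/2}\,b^{1/2}.$$
We fix $\tau_1$ so small that this implies
\begin{equation}\label{eq:closed}
b\le Cd_1,
\end{equation}
with $C$ independent of $\tau_*$.

\subsection{Concluding the proof of Theorem~\ref{thm:forward}}
\emph{Global existence.} Given the perturbed data on $\Sigma_{\tau_0}$, choose the lapse and shift equal to those of $\bar g$, and choose their time derivatives so that $Z=0$. Let $N_0=N+3$. If $d_0$ is small, Cauchy stability shows that the solution exists on $[\tau_1,\tau_0]$, satisfies \eqref{eq:close} there, and has $d_1\lesssim d$. After decreasing $d_0$, the bound \eqref{eq:closed} improves the assumption $\|\delta W\|_{C^3}\le\eta$ to $\|\delta W\|_{C^3}\le\eta/2$. By continuity the solution exists on all of $\cM$, and \eqref{eq:close} holds.

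\emph{Asymptotics.} The solution is smooth, so \eqref{eq:main} gives $E_{N'}=O(\tau^{-A})$ for every $N'\ge5$, with the same $A$. Interpolating with \eqref{eq:decay}, and using $\bar Y=\cO(\tau^\nu)$, we get $\|Y\|_{H^k}=O(\tau^{\nu/2})$ for every $k$. Thus all spatial derivatives of $W$ are bounded, and \eqref{eq:J} gives $W=\cO(1)$ by induction. Interpolation on unit intervals of $\log\tau$ then shows that $Y=\cO(\tau^{\nu/4})$.

It follows that $G,p,\ell$ converge to smooth limits, with errors $\cO(\tau^{\nu/4})$. The limit of $w$ is zero by \eqref{eq:decay}. The limit of $p$ has no zeros, since $W\in\mathcal U$. Hence $U$ is extremely tilted. The last statement of the theorem follows from Lemma~\ref{lem:normal}.

\emph{Completeness.} Let $t=-\log\tau$. Its Hessian with respect to $\bg$ is
$$-\de t^2-\tau^{-1}\nabla^2\tau+g^{00}\bg .$$
We have $t\to\infty$ along every future inextendible causal geodesic $x$, since $\Sigma$ is compact. Let a prime denote the derivative with respect to an affine parameter. Causality gives $|x'|\lesssim|\tau'|=\tau t'$ in the metric $\de\tau^2+h_0$. Moreover $\tau\nabla^2\tau\to0$, and $\bg(x',x')$ is constant. At late times, therefore,
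$$t''\le-\tfrac12(t')^2+C .$$
So $t'$ is bounded, and the affine parameter tends to infinity. The solution is thus future causally geodesically complete, and in particular it is the maximal future development. \qed

\section{Several fluids}\label{sec:several}
Let $T$ be the sum of $r$ tensors of the form in \eqref{eq:EE}, each of them divergence free, with parameters $K_a\in(1/3,1)$.

\begin{proof}[Proof of Theorem~\ref{thm:several}]
Each fluid has its own quantities $\mu_a,\eps_a,L_a,\gamma_a$. The unknown $W$ now contains $(p_a,\ell_a,q_a)$ for every $a$, and we take $\nu\le2\mu_a$ for all $a$. The source $S$ in \eqref{eq:R} becomes a sum, and it is still of the form $\tau^2F(W)$. Hence \eqref{eq:reduced} is unchanged.

In the equations of Lemma~\ref{lem:fluid} for the $a$-th fluid, the other fluids enter only through $\tau^2\Ric[g](V_a,V_a)$. This is a regular function of $W$, and it belongs to the term $F(W)$ in \eqref{eq:acoustic}. We define $E_N$ by summing the fluid terms of \eqref{eq:energy} over $a$. This energy controls $D^N\delta W$ with no weight in any $\eps_a$, so the coupling terms are admissible. Steps 1--4 of Section~\ref{sec:energy} then apply to each fluid separately and prove \eqref{eq:main}.

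In Lemma~\ref{lem:formal} we use the set of exponents generated by $1,2\mu_1,\dots,2\mu_r$. The condition $j_2=0$ becomes the summed version of \eqref{eq:data}. In Section~\ref{sec:existence} we solve the constraints by adjusting the first fluid only. The proofs of Lemma~\ref{lem:normal}, of uniqueness, and of the results of Section~\ref{sec:forward} apply as written, with one copy of each fluid equation for every $a$.
\end{proof}

\appendix
\section{Elliptic estimates}
The following Bochner-type inequality needs no lower bound on $\gamma$.

\begin{lemma}\label{lem:elliptic}
Let $\gamma^{ij}$ be a nonnegative symmetric $C^2$ tensor on the closed manifold $(\Sigma,h_0)$. For every smooth tensor field $\psi$,
$$\|D^2\psi\|_{\gamma\gamma}^2\le\|\gamma^{ij}D_iD_j\psi\|_{L^2}^2+C\|\psi\|_{H^1}^2 .$$
The constant depends only on $h_0$, $\|\gamma\|_{C^2}$ and the rank of $\psi$.
\end{lemma}

\begin{proof}
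Write $\psi_i=D_i\psi$ and $\psi_{ij}=D_iD_j\psi$, and let $\approx$ denote equality up to $O(\|\psi\|_{H^1}^2)$. Since $\psi_{ij}-\psi_{ji}=O(|\psi|)$,
$$2\langle\psi_{ij},\psi_l\rangle=D_i\langle\psi_j,\psi_l\rangle+D_j\langle\psi_i,\psi_l\rangle-D_l\langle\psi_i,\psi_j\rangle+O(|\psi||D\psi|).$$
Hence $\int\mathsf T^{ijl}\langle\psi_{ij},\psi_l\rangle\approx0$ for every $C^1$ tensor $\mathsf T$. In the following two integrations by parts, all terms with a derivative on $\gamma$ are of this form:
\begin{align*}
\int\gamma^{ik}\gamma^{jl}\langle\psi_{ij},\psi_{kl}\rangle&\approx-\int\gamma^{ik}\gamma^{jl}\langle D_k\psi_{ij},\psi_l\rangle\\
&\approx-\int\gamma^{ik}\gamma^{jl}\langle D_j\psi_{ki},\psi_l\rangle\approx\int\langle\gamma^{ik}\psi_{ki},\gamma^{jl}\psi_{jl}\rangle .
\end{align*}
The middle step uses $D_k\psi_{ij}-D_j\psi_{ki}=O(|\psi|+|D\psi|)$.
\end{proof}

\section{Sobolev estimates}
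We use two standard inequalities; see \cite[Chapter 13, \S3]{Tay}. The first is the product estimate
\begin{equation}\label{eq:product}
\|D^af_1\otimes D^bf_2\|_{L^2}\lesssim\|f_1\|_{L^\infty}\|f_2\|_{H^k}+\|f_1\|_{H^k}\|f_2\|_{L^\infty},\qquad a+b\le k .
\end{equation}
The second is Moser's inequality: if $F$ is smooth and $F(x,0)=0$, then $\|F(\cdot,f)\|_{H^k}\le C(\|f\|_{L^\infty})\|f\|_{H^k}$.

\begin{lemma}\label{lem:moser}
Let $F$ be regular on a fibrewise convex set containing the values of $z$ and $\bar z$. Suppose that $z$ is bounded in $C^1$ and that $\bar z$ is bounded in every $C^j$. Then for $k\ge1$, uniformly in $\tau$,
$$\|\delta F(z)\|_{H^k}\lesssim\|\delta z\|_{H^k},\qquad \|D^k\delta F(z)-F'(z)D^k\delta z\|_{L^2}\lesssim\|\delta z\|_{H^{k-1}} .$$
\end{lemma}

\begin{proof}
The first bound is Moser's inequality. For the second, write $D\delta F(z)=F'(z)D\delta z+F_1(x,\delta z)$, where $F_1$ is regular and $F_1(x,0)=0$. Then $\|F_1\|_{H^{k-1}}\lesssim\|\delta z\|_{H^{k-1}}$. It remains to estimate $[D^{k-1},F'(z)]D\delta z$, which vanishes if $k=1$. Split $F'(z)=F'(\bar z)+\delta F'$. The first part contributes at most $C\|\delta z\|_{H^{k-1}}$. By \eqref{eq:product}, the second contributes at most a constant times
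$$\|D\delta F'\|_{L^\infty}\|D\delta z\|_{H^{k-2}}+\|\delta F'\|_{H^{k-1}}\|D\delta z\|_{L^\infty},$$
which is also bounded by $C\|\delta z\|_{H^{k-1}}$.
\end{proof}

\end{document}
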